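\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bmo}{{\rm BMO}}
\newcommand{\vmo}{{\rm VMO}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\wX}{\widetilde X}
\newcommand{\e}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Iterated commutators and product BMO]{Iterated commutators and product BMO\\ on spaces of homogeneous type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 42B20, 42B35; Secondary 42B30, 43A85, 47B47}
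\keywords{Spaces of homogeneous type, product BMO, iterated commutator, paraproduct, weak factorization, VMO}

\begin{abstract}
We prove that the Chang--Fefferman space $\bmo$ on a product $X_1\times\cdots\times X_k$ of spaces of homogeneous type can be characterized by finitely many iterated commutators of Calder\'on--Zygmund operators, for every number $k$ of parameters. The result is a general criterion: a commutator characterization of $\bmo$ on each factor passes to the product whenever the operators involved generate $C^*$-algebras without representations of small dimension. Such families exist on every space with reverse doubling. On $\R^n$ it suffices to adjoin two wavelet shifts and their adjoints to the Riesz transforms. We deduce a weak factorization of the product Hardy space $H^1$, and a characterization of product $\vmo$ by compact commutators. The proof is by averaging and uses no covering lemma of Journ\'e type.
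\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the space $\bmo$ on a product $\wX=X_1\times\cdots\times X_k$ of spaces of homogeneous type. Han, Li and Ward~\cite{HLW} constructed this space, together with the product Hardy spaces and $\vmo$, from the orthonormal wavelets of Auscher and Hyt\"onen~\cite{AH}. As in the Euclidean theory of Chang and Fefferman~\cite{CF}, membership in $\bmo$ is a Carleson condition that has to be checked on all open sets. Our aim is to express this condition through singular integrals.

Let $\T_i$ be a finite family of Calder\'on--Zygmund operators on $X_i$ with $T1=T^*1=0$, whose linear span is closed under adjoints. We prove in Theorem~\ref{thm:main} that
\begin{equation}\label{eq:main}
 \|b\|_{\bmo(\wX)}\sim\max_{T_i\in\T_i}
 \big\|[T_1,[T_2,\dots[T_k,b]\dots]]\big\|_{L^2(\wX)\to L^2(\wX)}
\end{equation}
for every locally square integrable $b$, provided that each $\T_i$ has two properties. The first, which is necessary, is that \eqref{eq:main} holds in one parameter on $X_i$. The second is that the $C^*$-algebra generated by $\T_i$ has no representation of dimension less than a constant that depends only on the spaces. The criterion needs no regularity of the quasi-metrics and no reverse doubling.

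When reverse doubling does hold, we construct a family of five operators with both properties (Theorem~\ref{thm:examples}). On the line one may take the Hilbert transform, the two shifts
\[
 \psi_{j,l}\mapsto\psi_{j+1,2l},\qquad \psi_{j,l}\mapsto\psi_{j+1,2l+1}
\]
of the Meyer wavelet basis, and the adjoints of these shifts. For all families covered by the criterion we obtain a weak factorization of $H^1(\wX)$ (Theorem~\ref{thm:wf}), and we show that the commutators are compact exactly when $b\in\vmo(\wX)$ (Theorem~\ref{thm:vmo}).

Here is the background. In one parameter, \eqref{eq:main} for the Hilbert transform is Nehari's theorem combined with Fefferman's duality theorem. Coifman, Rochberg and Weiss~\cite{CRW} proved it for the Riesz transforms and derived the weak factorization of $H^1(\R^n)$. Uchiyama~\cite{U} characterized the compact commutators. In two parameters, Ferguson and Sadosky~\cite{FS} bounded the iterated commutator of Hilbert transforms from above by the product $\bmo$ norm, and from below by the weaker rectangular $\bmo$ norm. The upper bound for general Calder\'on--Zygmund operators on Euclidean spaces is due to Dalenc and Ou~\cite{DO}.

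The lower bound in \eqref{eq:main} was stated for Hilbert transforms by Ferguson and Lacey~\cite{FL}. Extensions to more parameters, to other singular integrals and to compactness followed in \cite{LT,LPPW,DP,LTW}. However, Volberg found a gap in the argument of~\cite{FL} that also affects the work built on it. Holmes, Treil and Volberg~\cite{HTV} describe the gap, and prove a lower bound for a dyadic shift in two parameters under an additional assumption on the symbol. They note that the only fully proved general lower bound is that of Blasco and Pott~\cite{BlP}, which is dyadic, has two parameters, and uses infinitely many commutators. Recently Bampouras and Perfekt~\cite{BaP}, and Li and Wang~\cite{LW}, recovered product $\bmo$ from the stronger assumption that the associated Hankel operator lies in a Schatten class.

This leaves a basic question. Can the product Carleson condition be detected by finitely many singular integrals, and what property of the operators makes this possible? We answer the first part affirmatively, and give a general sufficient condition for the second. The result is new even on $\R\times\R$. The condition is one of noncommutativity. In particular it does not cover the Hilbert or Riesz transforms on their own, and we do not prove the statement of~\cite{FL}.

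An iterated commutator contains paraproducts of $2^k$ types, and the usual difficulty is to separate them. We keep them together and proceed in four steps.

\textbf{1. Reduce to paraproducts.} On each factor, let $\Lambda_b$ be the sum of the dyadic paraproduct with symbol $b$ and its transpose. Then $[T,b]$ differs from $[T,\Lambda_b]$ by a remainder. On the product, remainders are controlled by $\bmo$ norms in $k-1$ variables. Induction through a norm of this kind appears in~\cite{LT}.

\textbf{2. Resolve the identity.} We find polynomials $A_j,B_j$ in the given operators with $\sum_jA_jB_j=\mathrm{Id}$, such that $\sum_jv_jA_j$ and $\sum_jv_jB_j$ have small norm for every unit vector $(v_j)$. This adapts the description of weakly mixing group representations by the absence of finite-dimensional subrepresentations; see~\cite{BR}.

\textbf{3. Average.} The commutators control $\Lambda_b-\sum_jA_j\Lambda_bB_j$, much as in Dixmier's averaging in operator algebras. The main observation is that the average $\sum_jA_j\Lambda_bB_j$ is itself small, modulo a remainder, and that this gain survives tensoring with paraproducts in the other variables.

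\textbf{4. Test and absorb.} The tensor product of the operators $\Lambda$ dominates the dyadic $\bmo$ norm. For two parameters this is due to Blasco and Pott~\cite{BlP}. The small terms from Step~3 can then be absorbed.

Section~\ref{sec:prelim} fixes the notation for dyadic cubes, product $\bmo$ and commutators. Section~\ref{sec:para} treats paraproducts and remainders, first on one factor and then on the product. The main theorem is proved in Section~\ref{sec:main}. The examples are constructed in Section~\ref{sec:examples}, and Section~\ref{sec:appl} contains the applications to $H^1$ and $\vmo$.

\section{Preliminaries}\label{sec:prelim}

Throughout, $(X,d,\mu)$ is a space of homogeneous type: $d$ is a quasi-metric, and $\mu$ is a regular Borel measure with $0<\mu(B(x,2r))\le C\mu(B(x,r))<\infty$. As in~\cite{HLW}, we assume that $\mu(X)=\infty$. Some power of $d$ is comparable to a metric~\cite{MS}. This change affects none of the spaces or classes of operators below, so we take $d$ to be a metric. We write $V(x,r)=\mu(B(x,r))$ and $V(x,y)=V(x,d(x,y))$. The product measure on $\wX$ is also denoted by $\mu$.

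The pairing $\langle f,g\rangle=\int fg\,d\mu$ is bilinear, $T^t$ is the transpose of $T$, and $\langle f\rangle_Q$ is the mean of $f$ over $Q$. Let $L^\infty_c(X)$ be the space of bounded functions with bounded support. Let $L^2_0(X)$ be the space of $L^2$ functions with bounded support and integral zero. It is dense in the atomic Hardy space $H^1(X)$, whose dual is $\bmo(X)$~\cite{CW}.

\subsection{Dyadic cubes and Haar functions}

A dyadic system $\D$ with parameter $\delta\in(0,1)$ is a sequence of successively finer Borel partitions of $X$, indexed by $n\in\Z$, such that each cube $Q$ of generation $n$ satisfies
\[
 B(y_Q,c\delta^n)\subset Q\subset B(y_Q,C\delta^n)
\]
for some point $y_Q$. By~\cite{HK} there are finitely many dyadic systems such that every ball $B$ lies in a cube $Q$ from one of them with $\mu(Q)\lesssim\mu(B)$. We fix these systems on each factor and use no others.

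Dyadic cubes have small boundaries~\cite{Ch}: there is $\vartheta>0$ such that
\begin{equation}\label{eq:boundary}
 \mu\{x\in Q:d(x,X\setminus Q)\le t\delta^n\}\lesssim t^\vartheta\mu(Q),\qquad t>0,
\end{equation}
for $Q$ of generation $n$. This holds for any system as above. Indeed, every cube $P$ has a descendant, a fixed number of generations below it, that carries a fixed proportion of $\mu(P)$ and stays away from $X\setminus P$. Iterating this fact gives \eqref{eq:boundary}.

For each cube, choose a real orthonormal basis of the functions that are supported on it, are constant on its children, and have integral zero. Together these Haar functions $h_I$ form an orthonormal basis of $L^2(X)$. We denote by $Q_I$, $y_I$ and $n(I)$ the cube, center and generation attached to $h_I$, and put
\[
 \ell_I=\delta^{n(I)},\qquad |I|=\mu(Q_I),\qquad e_I=\chi_{Q_I}/|I|,\qquad f_I=\langle f,h_I\rangle .
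\]
Each cube carries boundedly many Haar functions, $|h_I|\lesssim|I|^{-1/2}$, and $\|h_I\|_{H^1}\lesssim|I|^{1/2}$. Let $E_n$ be the conditional expectation onto generation $n$, and let $\Delta_n=E_{n+1}-E_n$. The proximity of two indices is measured by
\[
 \sigma(I,J)=\frac{\min(\ell_I,\ell_J)}{\ell_I+\ell_J+d(y_I,y_J)} .
\]

\subsection{Symbols and product $\bmo$}

\begin{definition}
(Symbols) A \emph{symbol} on $\wX$ is a $k$-linear form $b$ on $L^2_0(X_1)\times\cdots\times L^2_0(X_k)$ that is $L^2$-continuous in each argument, when that argument is supported in a fixed ball.
\end{definition}

Every function that is square integrable on bounded sets defines a symbol by integration. When $k=1$, every symbol arises in this way. Fixing the $i$th argument to be $y$ gives a symbol $b^{(i)}(y)$ in the remaining variables.

Let $\D=(\D_1,\dots,\D_k)$ be a choice of one dyadic system on each factor. For $R=(I_1,\dots,I_k)$, let $Q_R$, $h_R$ and $e_R$ be the products of the $Q_{I_i}$, $h_{I_i}$ and $e_{I_i}$, and let $b_R=b(h_{I_1},\dots,h_{I_k})$. Define
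\[
 \|b\|_\D=\sup_{0<\mu(\Omega)<\infty}\Big(\frac1{\mu(\Omega)}\sum_{Q_R\subset\Omega}|b_R|^2\Big)^{1/2},
 \qquad \|b\|_{\bmo}=\max_\D\|b\|_\D .
\]
Restricting $\Omega$ to open sets gives an equivalent quantity, by the strong maximal theorem. We use this as our definition of product $\bmo$. By the dyadic structure theorem of Kairema, Li, Pereyra and Ward~\cite{KLPW}, it gives the space $\bmo(\wX)$ of~\cite{HLW}, with an equivalent norm. By~\cite{HLW} that space is the dual of the product Hardy space $H^1(\wX)$. Tensor products of functions from the spaces $L^2_0(X_i)$ span a dense subspace of $H^1(\wX)$.

We also need the lower-order norm
\[
 \|b\|_-=\max_i\,\sup\big\{\|b^{(i)}(y)\|_{\bmo}:y\in L^2_0(X_i),\ \|y\|_{H^1}\le1\big\}.
\]
For $k=1$, the $\bmo$ norm of a scalar is understood to be its modulus.

\begin{lemma}\label{lem:lower}
We have $\|b\|_-\lesssim\|b\|_{\bmo}$. If $\|b\|_-<\infty$, then $b$ extends to a bounded form on $H^1(X_1)\times\cdots\times H^1(X_k)$, and $|b_R|\lesssim\|b\|_-\,\mu(Q_R)^{1/2}$.
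\end{lemma}

\begin{proof}
Fix $i$, dyadic systems on the other factors, and a set $\Omega'$ in their product. Let $(c_{R'})$ be a finitely supported unit vector in $\ell^2$, indexed by those $R'$ with $Q_{R'}\subset\Omega'$. Consider the one-parameter symbol
\[
 a(y)=\mu(\Omega')^{-1/2}\sum_{R'}c_{R'}\,b^{(i)}(y)_{R'} .
\]
Suppose that $y$ is supported in a ball $B$, and take a dyadic cube $Q\supset B$ of comparable measure. Expand $y$ in the Haar functions of the subcubes of $Q$, and use the Carleson condition on $Q\times\Omega'$. This gives $|a(y)|\lesssim\|b\|_{\bmo}\,\mu(B)^{1/2}\|y\|_2$. Hence $\|a\|_{\bmo(X_i)}\lesssim\|b\|_{\bmo}$, and the first assertion follows by duality. Applying it successively in each variable gives the other two.
\end{proof}

The next inequality is the familiar sequence form of $H^1$--$\bmo$ duality. We need it for index sets in which a rectangle may occur repeatedly.

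\begin{lemma}\label{lem:carleson}
Let $(Q_R)$ be any countable indexed family of rectangles from $\D$, and put $e_R=\chi_{Q_R}/\mu(Q_R)$. If $\sum_{Q_R\subset\Omega}|a_R|^2\le\mu(\Omega)$ for all $\Omega$, then
\[
 \sum_R|a_R||c_R|\le C_k\int\Big(\sum_R|c_R|^2e_R\Big)^{1/2}d\mu .
\]
\end{lemma}

\begin{proof}
Call the integrand $s$, assume that it is integrable, and let $\Omega_l=\{s>2^l\}$. Each $R$ with $c_R\ne0$ belongs to exactly one of the classes
\[
 \mathcal R_l=\{R:\mu(Q_R\cap\Omega_l)>\mu(Q_R)/2\ge\mu(Q_R\cap\Omega_{l+1})\}.
\]
By Doob's inequality in each variable, the union $\widetilde\Omega_l$ of the rectangles in $\mathcal R_l$ has measure at most $C_k\mu(\Omega_l)$. Also
\[
 \sum_{\mathcal R_l}|c_R|^2\le2\int_{\widetilde\Omega_l\setminus\Omega_{l+1}}s^2\,d\mu\lesssim4^l\mu(\Omega_l).
\]
Apply the Cauchy--Schwarz inequality on each class, and sum over $l$.
\end{proof}

\subsection{Calder\'on--Zygmund operators and commutators}

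A \emph{Calder\'on--Zygmund operator} is a bounded operator $T$ on $L^2(X)$ that is given off the diagonal by a kernel with $|K(x,y)|\lesssim V(x,y)^{-1}$ and, for some $\gamma>0$,
\[
 |K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\lesssim\Big(\frac{d(x,x')}{d(x,y)}\Big)^\gamma\frac1{V(x,y)}
\]
whenever $d(x,x')\le d(x,y)/2$. It is \emph{cancellative} if $T1=T^*1=0$, that is, if $\int Ty=\int T^ty=0$ for all $y\in L^2_0(X)$. Put
\[
 C_T(f,g)=f\cdot T^tg-Tf\cdot g .
\]
For $f,g\in L^\infty_c(X)$ this function lies in $L^2_0(X)$, and $\langle[T,b]f,g\rangle=\langle b,C_T(f,g)\rangle$. Accordingly, the iterated commutator of a symbol $b$ with $T_1,\dots,T_k$ is the bilinear form on the algebraic tensor product of the spaces $L^\infty_c(X_i)$ given by
\[
 (f_1\otimes\cdots\otimes f_k,\ g_1\otimes\cdots\otimes g_k)\mapsto b\big(C_{T_1}(f_1,g_1),\dots,C_{T_k}(f_k,g_k)\big).
\]
Its norm, which may be infinite, is taken with respect to $L^2(\wX)\times L^2(\wX)$.

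\section{Paraproducts and remainders}\label{sec:para}

In this section one dyadic system is fixed on each factor.

\subsection{One-parameter paraproducts and remainders}

We work with two classes of bounded bilinear maps from $L^2(X)\times L^2(X)$ to $H^1(X)$.

\begin{definition}
(Elementary paraproducts) An \emph{elementary paraproduct} is a map
\begin{equation}\label{eq:elem}
 \beta(f,g)=\sum_{I\in\mathcal J}\sum_j\langle U_jf\rangle_{\widehat Q_I}\,(V_jg)_I\,h_I ,
\end{equation}
or a map of this form with $f$ and $g$ interchanged. Here $\mathcal J$ is any set of Haar indices, $\widehat Q_I$ is a dyadic cube containing $Q_I$, and $(U_j)$, $(V_j)$ are finite families of bounded operators on $L^2(X)$. We write $\|U\|$ for the norm of $f\mapsto(U_jf)_j$ as a map into $L^2(X;\ell^2)$, and define $\|V\|$ likewise.
\end{definition}

The square function of the coefficients in \eqref{eq:elem} is at most the dyadic maximal function of $|Uf|$ times $(\sum_{I,j}|(V_jg)_I|^2e_I)^{1/2}$. It is therefore integrable. By Lemma~\ref{lem:carleson} and duality, the series converges unconditionally in $H^1(X)$, and $\beta$ is bounded.

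\begin{definition}
(Remainders) A bilinear map $\rho:L^2\times L^2\to H^1$ is a \emph{remainder} if there is a constant $C$ such that
\[
 \Big|\sum_{r,s}\mathbf b\big(\rho(f_s,g_r)\big)_{rs}\Big|\le C\Big(\sum_s\|f_s\|_2^2\Big)^{1/2}\Big(\sum_r\|g_r\|_2^2\Big)^{1/2}
\]
for all finite sequences $(f_s)$, $(g_r)$ and all matrix-valued linear maps $\mathbf b$ on $H^1$ with $\|\mathbf b(y)\|_{\rm op}\le\|y\|_{H^1}$. The least such $C$ is the norm of the remainder.
\end{definition}

Remainders are preserved by absolutely convergent sums, by interchanging $f$ and $g$, and by composition with bounded operators in either argument. The Cauchy--Schwarz inequality shows that the following two maps are remainders:
\begin{align}
 &\sum_{I,J}f_Ig_J\,y_{IJ},&&\text{if the matrix }\big(\|y_{IJ}\|_{H^1}\big)\text{ is bounded on }\ell^2;\label{eq:R1}\\
 &\sum_I\lambda_I(f)\,g_I\,h_I,&&\text{if the }\lambda_I\text{ are linear and }\sum_I|I||\lambda_I(f)|^2\lesssim\|f\|_2^2 .\label{eq:R2}
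\end{align}
A finite sum of elementary paraproducts and remainders is called \emph{admissible}.

Our basic admissible map is
\[
 \Lambda(f,g)=\sum_I\big(\langle f\rangle_{Q_I}g_I+\langle g\rangle_{Q_I}f_I\big)h_I .
\]
Let $\Lambda_N$ be the same sum restricted to $-N\le n(I)<N$, so that
\begin{equation}\label{eq:window}
 \Lambda_N(f,g)=\Lambda(E_Nf,E_Ng)-\Lambda(E_{-N}f,E_{-N}g).
\end{equation}
Given an integer $m\ge1$, we group the Haar indices into \emph{$m$-blocks}. For $s\in\Z$ and a cube $Q$ of generation $(s-1)m$, the corresponding block is
\[
 \B=\{I:\ sm\le n(I)<(s+1)m,\ Q_I\subset Q\},
\]
and we set $\widehat Q_I=Q$ for $I\in\B$. Let $\Lambda_N^m$ be obtained from $\Lambda_N$ by taking the means over $\widehat Q_I$ instead of $Q_I$. Finally, for a bilinear map $\beta$ and a bounded operator $T$, put
\[
 \partial_T\beta(f,g)=\beta(f,T^tg)-\beta(Tf,g).
\]

The main result of this subsection is the following.

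\begin{prop}\label{prop:dec}
Let $T$ be a cancellative Calder\'on--Zygmund operator. The following maps are remainders, with norms bounded independently of $N$:
\begin{enumerate}
\item[(a)] $C_T-\partial_T\Lambda$;
\item[(b)] $\partial_T\Lambda_N(f,g)-C_T(E_Nf,E_Ng)+C_T(E_{-N}f,E_{-N}g)$;
\item[(c)] $\Lambda_N-\Lambda_N^m$, for each fixed $m$.
\end{enumerate}
In particular, $C_T$ is admissible.
\end{prop}

The proof rests on an estimate of a kind that is familiar from Haar function proofs of the $T(b)$ theorem~\cite{CJS,Ch}. We prove it after the proposition.

\begin{lemma}\label{lem:haar}
If $T$ is a cancellative Calder\'on--Zygmund operator, then for some $\kappa>0$ the matrix $\big(|\langle Th_I,h_J\rangle|\,\sigma(I,J)^{-\kappa}\big)$ is bounded on $\ell^2$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:dec}]
(a) For $f,g\in L^2$ we have, in $L^1$,
\[
 fg=\Lambda(f,g)+\sum_If_Ig_I\,e_I+\sum_{Q_I=Q_J}f_Ig_J\,(h_Ih_J-\langle h_I,h_J\rangle e_I).
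\]
Indeed, every term is a bounded bilinear map into $L^1$, and the identity holds for pairs of Haar functions. The last sum is a remainder by \eqref{eq:R1}, since its terms are bounded multiples of atoms. Now apply $\partial_T$. The left side becomes $C_T$, and the middle sum becomes
\[
 \sum_{I,J}f_Ig_J\,\langle Th_I,h_J\rangle\,(e_I-e_J).
\]
Joining $Q_I$ to $Q_J$ by a chain of balls gives $\|e_I-e_J\|_{H^1}\lesssim1+\log(1/\sigma(I,J))$. So this is a remainder by Lemma~\ref{lem:haar} and \eqref{eq:R1}.

(b) In view of (a) and \eqref{eq:window}, it suffices to show that
\[
 \Lambda\big(E_nf,[E_n,T^t]g\big)-\Lambda\big([E_n,T]f,E_ng\big)
\]
is a remainder, uniformly in $n$. The two terms are symmetric, so we treat the second. For every $p$,
\[
 \Lambda(\Delta_pf,E_ng)=\sum_{p<n(I)<n}\langle\Delta_pf\rangle_{Q_I}\,g_Ih_I+\sum_{n(I)=p}\langle E_ng\rangle_{Q_I}\,f_Ih_I .
\]
By \eqref{eq:R2} this is a remainder of norm $O(1+|n-p|)$. Next,
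\[
 [E_n,T]=\sum_{p<n\le q}(\Delta_pT\Delta_q-\Delta_qT\Delta_p),
\]
and Lemma~\ref{lem:haar} gives $\|\Delta_pT\Delta_q\|\lesssim\delta^{\kappa|p-q|}$ for all $p,q$. The total norm is therefore at most a constant times $\sum_{p<n\le q}(1+q-p)\delta^{\kappa(q-p)}$, which is finite and independent of $n$.

(c) Let $\hat n=m(\lfloor n/m\rfloor-1)$. Then
\[
 \sum_I|I|\,\big|\langle f\rangle_{Q_I}-\langle f\rangle_{\widehat Q_I}\big|^2\lesssim\sum_n\|(E_n-E_{\hat n})f\|_2^2\le2m\|f\|_2^2 ,
\]
and \eqref{eq:R2} applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:haar}]
The hypotheses are symmetric in $T$ and $T^t$, so we may assume that $n(I)=n(J)+s$ with $s\ge0$. It is enough to show that, for fixed $s$ and fixed $n(J)$, the corresponding part of the matrix has norm $O(\delta^{cs})$ for some $c>0$. We use Schur's test with the weights $|I|^{1/2}$.

For $d(x,y_I)\ge C\ell_I$ the kernel estimates give
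\[
 |Th_I(x)|\lesssim|I|^{1/2}\Big(\frac{\ell_I}{d(x,y_I)}\Big)^\gamma\frac1{V(y_I,x)} .
\]
Together with $\|Th_I\|_2\lesssim1$, this yields
\begin{equation}\label{eq:tail}
 \int_{d(x,y_I)\ge u}|Th_I|\,d\mu\lesssim|I|^{1/2}\Big(\frac{\ell_I}{\ell_I+u}\Big)^\gamma,\qquad u\ge0 .
\end{equation}

First consider the pairs with $d(y_I,y_J)\ge C'\ell_J$, where $C'$ is large. For them
\[
 |\langle Th_I,h_J\rangle|\lesssim\frac{(|I||J|)^{1/2}}{V(y_I,y_J)}\,\sigma(I,J)^\gamma .
\]
Summing over dyadic annuli shows that both Schur sums are $O(\delta^{(\gamma-\kappa)s})$ if $\kappa<\gamma$.

For the remaining pairs, $\sigma(I,J)\sim\delta^s$. Let $u_I$ be the distance from $y_I$ to the complement of the cube of generation $n(J)+1$ that contains it. The function $h_J$ is constant on $B(y_I,u_I)$, and $\int Th_I=0$. Hence \eqref{eq:tail} gives
\[
 |\langle Th_I,h_J\rangle|\lesssim\Big(\frac{|I|}{|J|}\Big)^{1/2}\Big(\frac{\ell_I}{\ell_I+u_I}\Big)^\gamma .
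\]
Each $I$ is paired with boundedly many $J$, so the Schur sum over $J$ is $O(\delta^{-\kappa s})$. Now fix $J$. By \eqref{eq:boundary}, the indices with $u_I\le\delta^{s/2}\ell_J$ satisfy $\sum|I|\lesssim\delta^{\vartheta s/2}|J|$. For the other indices the last factor above is at most $\delta^{\gamma s/2}$. Thus the Schur sum over $I$ is $O(\delta^{(\gamma_1-\kappa)s})$, where $\gamma_1=\min(\gamma,\vartheta)/2$. The norm of this part is $O(\delta^{(\gamma_1/2-\kappa)s})$, and any $\kappa<\gamma_1/2$ will do.
\end{proof}

\subsection{Product paraproducts and remainders}

Let $\beta_i:L^2(X_i)\times L^2(X_i)\to H^1(X_i)$ be bounded bilinear maps, and let $\|b\|_-<\infty$. By Lemma~\ref{lem:lower}, the formula
\[
 (\otimes_i\beta_i)_b(\otimes_if_i,\otimes_ig_i)=b\big(\beta_1(f_1,g_1),\dots,\beta_k(f_k,g_k)\big)
\]
defines a bilinear form on the algebraic tensor product of the spaces $L^2(X_i)$. We write $\|(\otimes_i\beta_i)_b\|$ for its norm with respect to $L^2(\wX)$. For $\beta_i=C_{T_i}$ this is the norm of the iterated commutator, since $L^\infty_c(X_i)$ is dense in $L^2(X_i)$ and $C_{T_i}$ is continuous. Replacing $\beta_i(f,g)$ by $\beta_i(Af,Bg)$ multiplies the norm by at most $\|A\|\|B\|$.

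For a set $\B$ of Haar indices, let $P_\B$ be the orthogonal projection onto the span of the corresponding Haar functions. Part (b) of the next proposition will provide the small constant in our argument.

\begin{prop}\label{prop:para}
Let $\beta_1,\dots,\beta_k$ be elementary paraproducts with data $\mathcal J_i,U^i,V^i$. Let $\mathfrak m$ be the $\D$-norm of the array $(b_R)$ restricted to $\mathcal J_1\times\cdots\times\mathcal J_k$.
\begin{enumerate}
\item[(a)] We have $\|(\otimes_i\beta_i)_b\|\le C_k\,\mathfrak m\prod_i\|U^i\|\|V^i\|$.
\item[(b)] Suppose that, for one value of $i$, the set $\mathcal J_i$ is partitioned into finite sets $\B$ on which $\widehat Q_I$ is constant. Suppose also that there are linear maps $W_\B$ from $L^2(X_i)$ to Hilbert spaces such that
\begin{equation}\label{eq:block}
 \Big\|P_\B\sum_jv_jV^i_jg\Big\|_2\le|v|\,\|W_\B g\|,\qquad\sum_\B\|W_\B g\|^2\le\theta^2\|g\|_2^2
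\end{equation}
for all $g$ and all scalar vectors $v=(v_j)$ with Euclidean norm $|v|$. Then the factor $\|V^i\|$ in {\rm(a)} may be replaced by $\theta$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (a) is the case of (b) in which every $\B$ is a singleton $\{I\}$ and $W_\B g=((V^i_jg)_I)_j$. To prove (b), we may assume that $i=1$. Interchanging the two arguments of the form if necessary, we may also assume that $\beta_1$ is as in \eqref{eq:elem}. Let $Z$ be the set of those $i$ for which $f$ and $g$ are interchanged in $\beta_i$, so that $1\notin Z$.

In this proof we use the indices $R=(\B,I_2,\dots,I_k)$, with rectangles $Q_R=\widehat Q_\B\times Q_{I_2}\times\cdots\times Q_{I_k}$ and $e_R=\chi_{Q_R}/\mu(Q_R)$. We write $R=(R_Z,R_{Z^c})$, and split $e_R$ accordingly. Grouping terms gives
\[
 (\otimes_i\beta_i)_b(F,G)=\sum_Rb_R\cdot c_R,\qquad b_R,c_R\in\ell^2(\B),
\]
where $b_R$ collects the Haar coefficients of $b$ with $I_1\in\B$. Since $Q_I\subset\widehat Q_\B$ for $I\in\B$, we have $\sum_{Q_R\subset\Omega}|b_R|^2\le\mathfrak m^2\mu(\Omega)$.

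We next define Hilbert space valued functions $F_{R_Z}(x_{Z^c})$ and $G_{R_{Z^c}}(x_Z)$. To obtain $F_{R_Z}$, apply $U^i$ to $F$ for $i\notin Z$, and for $i\in Z$ apply $V^i$ and take the Haar coefficient of index $I_i$. To obtain $G_{R_{Z^c}}$, do the same to $G$ with $Z$ and $Z^c$ exchanged, except that in the first variable we apply $W_\B$. Then
\begin{equation}\label{eq:FG}
\begin{split}
 \sum_{R_Z}\|F_{R_Z}\|_2^2&\le\|F\|_2^2\prod_{i\notin Z}\|U^i\|^2\prod_{i\in Z}\|V^i\|^2,\\
 \sum_{R_{Z^c}}\|G_{R_{Z^c}}\|_2^2&\le\theta^2\|G\|_2^2\prod_{i\in Z}\|U^i\|^2\prod_{i\notin Z,\ i\ne1}\|V^i\|^2 .
\end{split}
\end{equation}
Let $F_R$ and $G_R$ be the means of these functions over the cubes $\widehat Q$ in their remaining variables. We claim that $|c_R|\le|F_R||G_R|$. Indeed, $c_R$ is a sum over the operator indices $j_1,\dots,j_k$. For fixed $j_2,\dots,j_k$, apply \eqref{eq:block} to the sum over $j_1$, with $v$ formed from the components of $F_R$. Then use the Cauchy--Schwarz inequality in $j_2,\dots,j_k$.

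Let $M$ denote the dyadic strong maximal operator in the relevant variables. On $Q_R$ we have $|F_R|\le M|F_{R_Z}|$ and $|G_R|\le M|G_{R_{Z^c}}|$. Therefore
\[
 \sum_R|c_R|^2e_R\le\Big(\sum_{R_Z}\big(M|F_{R_Z}|\big)^2e_{R_Z}\Big)\Big(\sum_{R_{Z^c}}\big(M|G_{R_{Z^c}}|\big)^2e_{R_{Z^c}}\Big).
\]
By Doob's inequality, the integrals of the two factors are at most $C_k$ times the two sums in \eqref{eq:FG}. Lemma~\ref{lem:carleson} and the Cauchy--Schwarz inequality complete the proof.
\end{proof}

\begin{prop}\label{prop:adm}
Let $\beta_1,\dots,\beta_k$ be admissible. Then $\|(\otimes_i\beta_i)_b\|\lesssim\|b\|_{\bmo}$. If one of the $\beta_i$ is a remainder, then $\|(\otimes_i\beta_i)_b\|\lesssim\|b\|_-$. The constants depend only on the spaces, the number of terms in the $\beta_i$, the norms of the remainders, and the norms $\|U\|$, $\|V\|$ of the paraproducts.
\end{prop}

\begin{proof}
We use induction on $k$, the case of no variables being trivial. Suppose that $\beta_1$ is a remainder. Write $F=\sum_sf_s\otimes F_s$ and $G=\sum_rg_r\otimes G_r$, where $(F_s)$ and $(G_r)$ are finite orthonormal systems in the other variables. For $y\in H^1(X_1)$, put
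\[
 \mathbf b(y)_{rs}=(\otimes_{i\ge2}\beta_i)_{b^{(1)}(y)}(F_s,G_r).
\]
By the induction hypothesis, $\|\mathbf b(y)\|_{\rm op}\lesssim\|b\|_-\|y\|_{H^1}$. Since
\[
 (\otimes_i\beta_i)_b(F,G)=\sum_{r,s}\mathbf b\big(\beta_1(f_s,g_r)\big)_{rs},
\]
the second assertion follows from the definition of a remainder. For the first, expand the tensor product. Terms containing a remainder are bounded by the second assertion and Lemma~\ref{lem:lower}. The others are bounded by Proposition~\ref{prop:para}(a).
\end{proof}

\section{The commutator characterization of product $\bmo$}\label{sec:main}

Given finite families $\T_1,\dots,\T_k$, let $\cc(b)$ denote the right side of \eqref{eq:main}.

\begin{theorem}\label{thm:main}
\textup{(Commutator characterization)} Let $X_1,\dots,X_k$ be spaces of homogeneous type of infinite measure. There is an integer $L$, depending only on these spaces, with the following property. For each $i$, let $\T_i$ be a finite family of cancellative Calder\'on--Zygmund operators on $X_i$ whose linear span is closed under adjoints. Assume that
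\begin{enumerate}
\item[(H1)] $\|b\|_{\bmo(X_i)}\lesssim\max_{T\in\T_i}\|[T,b]\|$ for every locally square integrable function $b$ on $X_i$;
\item[(H2)] the unital $C^*$-algebra generated by $\T_i$ in $B(L^2(X_i))$ has no unital representation on $\C^n$ with $1\le n<L$.
\end{enumerate}
Then a symbol $b$ on $\wX$ belongs to $\bmo(\wX)$ if and only if $\cc(b)<\infty$, and $\|b\|_{\bmo}\sim\cc(b)$.
\end{theorem}

The proof needs two lemmas, which are proved after the theorem. The first is the only place where (H2) is used.

\begin{lemma}\label{lem:mix}
\textup{(Resolution of the identity)} Let $\T$ be a finite family of operators on $L^2(X)$ whose span is closed under adjoints, and suppose that $\T$ satisfies {\rm(H2)}. Put $\e=2/\sqrt L$. Then there are finitely many noncommutative polynomials $A_j,B_j$ in the members of $\T$ such that
\[
 \sum_jA_jB_j=\mathrm{Id},\qquad\Big\|\sum_jA_jA_j^*\Big\|\le4,\qquad\Big\|\sum_jB_j^*B_j\Big\|\le4,
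\]
and, for all scalar vectors $v$,
\[
 \Big\|\sum_jv_jA_j\Big\|\le\e|v|,\qquad\Big\|\sum_jv_jB_j\Big\|\le\e|v| .
\]
\end{lemma}

\begin{lemma}\label{lem:block}
\textup{(Localization to blocks)} Let $(V_j)$ be finitely many polynomials in cancellative Calder\'on--Zygmund operators, with $\|\sum_jv_jV_j\|\le\e|v|$ for all $v$. For all sufficiently large $m$, condition \eqref{eq:block} holds for the $m$-blocks with $\theta=C_1\e$. The constant $C_1$ depends only on $X$ and the dyadic system.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bound $\cc(b)\lesssim\|b\|_{\bmo}$ follows from Propositions~\ref{prop:dec} and~\ref{prop:adm}. We prove the reverse bound by induction on $k$. For $k=1$ it is (H1). Let $k\ge2$, take $L$ large enough for every choice of $k-1$ of the factors, and assume that $\cc(b)<\infty$.

\smallskip\noindent\textbf{Step 1. The lower-order norm.}
Fix $i$. In the other variables, fix operators $T_l\in\T_l$ and test functions $F',G'$ of norm one. Let $a(y)$ be the value at $(F',G')$ of the iterated commutator of $b^{(i)}(y)$ with these operators. Then $a$ is a symbol on $X_i$, and $\|[T,a]\|\le\cc(b)$ for $T\in\T_i$. By (H1), $|a(y)|\lesssim\cc(b)\|y\|_{H^1}$. Taking the supremum over $T_l$, $F'$ and $G'$ and using the induction hypothesis, we obtain
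\begin{equation}\label{eq:step1}
 \|b\|_-\lesssim\cc(b).
\end{equation}

Now fix $\D$ and $N$. Let $\mathfrak m$ be the $\D$-norm of the array $(b_R)$ restricted to the indices with $-N\le n(I_i)<N$ for all $i$. By Lemma~\ref{lem:lower}, $\mathfrak m\lesssim N^{k/2}\|b\|_-<\infty$. It suffices to show that $\mathfrak m\lesssim\cc(b)$, uniformly in $N$. In what follows, $\Lambda_N$, $\Psi_N$, $\Theta_N$ and $\rho_N$ denote maps on each factor, and we omit the index of the factor.

\smallskip\noindent\textbf{Step 2. Testing.}
We claim that
\begin{equation}\label{eq:step2}
 \mathfrak m\le\|(\otimes\Lambda_N)_b\|.
\end{equation}
Let $\mathcal R$ be a finite set of indices in the above range, and let $\Omega$ be the union of their rectangles. Take $F=\chi_\Omega$ and $G=\sum_{R\in\mathcal R}\overline{b_R}\,h_R$. Then
\[
 (\otimes\Lambda_N)_b(F,G)=\sum_{Z\subset\{1,\dots,k\}}\sum_Rb_R\,\langle F,h_{R_Z}\otimes e_{R_{Z^c}}\rangle\,\langle G,e_{R_Z}\otimes h_{R_{Z^c}}\rangle .
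\]
If the last factor is nonzero, then $Q_R$ is contained in a rectangle from $\mathcal R$. In that case $F=1$ on $Q_R$, so the middle factor is $1$ for $Z=\emptyset$ and $0$ otherwise. The whole sum is therefore $\sum_{\mathcal R}|b_R|^2$. Since $\|F\|_2^2=\mu(\Omega)$ and $\|G\|_2^2=\sum_{\mathcal R}|b_R|^2$, this proves \eqref{eq:step2}.

\smallskip\noindent\textbf{Step 3. Averaging.}
On each factor, take $A_j,B_j$ from Lemma~\ref{lem:mix}. Choose $m$ so that Lemma~\ref{lem:block} applies to both $(A_j^t)$ and $(B_j)$, and define
\[
 \Psi_N(f,g)=\sum_j\Lambda_N^m(B_jf,A_j^tg).
\]
Because $\sum_jA_jB_j=\mathrm{Id}$, we have
\[
 \Lambda_N(f,g)-\sum_j\Lambda_N(B_jf,A_j^tg)=\sum_j\partial_{B_j}\Lambda_N(f,A_j^tg).
\]
Expand the right side by the Leibniz rule
\[
 \partial_{AB}\beta(f,g)=\partial_B\beta(f,A^tg)+\partial_A\beta(Bf,g),
\]
and then apply Proposition~\ref{prop:dec}(b) and (c). The result is
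\[
 \Lambda_N-\Psi_N=\Theta_N+\rho_N .
\]
Here $\Theta_N$ is a sum of maps $C_T(Af,Bg)$ with $T$ in the given family, and $\rho_N$ is a remainder. The number of terms, the norms of the operators $A$ and $B$, and the norm of $\rho_N$ are bounded independently of $N$.

It follows that $\|(\otimes\Theta_N)_b\|\lesssim\cc(b)$. Every other term in the expansion of $\otimes(\Theta_N+\rho_N)$ has admissible factors, at least one of which is a remainder. By Proposition~\ref{prop:adm} and \eqref{eq:step1},
\begin{equation}\label{eq:step3}
 \big\|\big(\otimes(\Lambda_N-\Psi_N)\big)_b\big\|\le C\,\cc(b),
\end{equation}
where $C$ is independent of $N$ and $b$.

\smallskip\noindent\textbf{Step 4. Absorption.}
The map $\Lambda_N$ is a sum of two elementary paraproducts with $\|U\|=\|V\|=1$. The map $\Psi_N$ is also a sum of two. In one of them $(U_j,V_j)=(B_j,A_j^t)$, and in the other $(U_j,V_j)=(A_j^t,B_j)$. In both cases $\|U\|,\|V\|\le2$, and \eqref{eq:block} holds with $\theta=C_1\e$. All of these paraproducts involve only the generations $-N\le n(I)<N$.

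The difference $\otimes(\Lambda_N-\Psi_N)-\otimes\Lambda_N$ is a signed sum of $2^k-1$ tensor products, each with at least one factor $\Psi_N$. Apply Proposition~\ref{prop:para}(b), taking the gain from one such factor. The difference has norm at most $C_0\e\,\mathfrak m$, where $C_0$ depends only on $k$ and on the constants $C_1$. With \eqref{eq:step2} and \eqref{eq:step3}, this gives
\[
 \mathfrak m\le C\,\cc(b)+C_0\e\,\mathfrak m .
\]
The constant $C_0$ does not depend on $L$ or on the operators. We may therefore require from the start that $\e=2/\sqrt L\le1/(2C_0)$. Since $\mathfrak m$ is finite, we conclude that $\mathfrak m\le2C\,\cc(b)$.
\end{proof}

We now prove the two lemmas.

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
Let $\mathfrak A$ be the unital $C^*$-algebra generated by $\T$, and let $\mathcal K$ be the unit ball of its dual, with the weak$^*$ topology. We first show that there are finitely many unitaries $u_j\in\mathfrak A$, and weights $p_j\ge0$ with sum one, such that
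\begin{equation}\label{eq:mixing}
 \sum_jp_j|\varphi(u_j)|^2<2/L\qquad\text{for all }\varphi\in\mathcal K .
\end{equation}
Suppose that this fails. Then the convex hull of the functions $\varphi\mapsto|\varphi(u)|^2$, with $u$ unitary, misses the open convex set of real continuous functions on $\mathcal K$ with maximum less than $2/L$. By the Hahn--Banach theorem there is a probability measure $\nu$ on $\mathcal K$ such that
\begin{equation}\label{eq:nu}
 \int|\varphi(u)|^2\,d\nu(\varphi)\ge2/L\qquad\text{for every unitary }u\in\mathfrak A .
\end{equation}

Choose a countable dense subgroup $\Gamma$ of the unitary group of $\mathfrak A$, and a symmetric probability measure $\lambda$ on $\Gamma$ with full support. Put
\[
 F_n(\varphi)=\sum_{u\in\Gamma}\lambda^{*2n}(u)\,|\varphi(u)|^2 .
\]
Each $\varphi\in\mathcal K$ has the form $\varphi(a)=(\pi(a)\xi,\zeta)$, where $\pi$ is a unital representation and $\|\xi\|,\|\zeta\|\le1$. The map $\Phi(Y)=\sum_u\lambda(u)\pi(u)Y\pi(u)^*$ is a self-adjoint contraction on the Hilbert--Schmidt class, and it preserves positivity and trace. Moreover $F_n(\varphi)=(\Phi^{2n}(\xi\xi^*)\zeta,\zeta)$.

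By the spectral theorem, $\Phi^{2n}(\xi\xi^*)$ converges in the Hilbert--Schmidt norm to an operator $Y$ with $\Phi^2(Y)=Y$. This operator is positive, and its trace is at most one. By the strict convexity of the Hilbert--Schmidt norm, $Y$ commutes with $\pi(\Gamma)$, and hence with $\pi(\mathfrak A)$. The eigenspace of any positive eigenvalue of $Y$ is thus a finite-dimensional representation of $\mathfrak A$. By (H2) its dimension is at least $L$, so $\|Y\|\le1/L$. We have shown that $\lim_nF_n(\varphi)\le1/L$ for every $\varphi$. By dominated convergence this contradicts \eqref{eq:nu}, and \eqref{eq:mixing} follows.

The operators $B_j=\sqrt{p_j}\,u_j$ and $A_j=B_j^*$ satisfy
\[
 \sum_jA_jB_j=\sum_jA_jA_j^*=\sum_jB_j^*B_j=\mathrm{Id}.
\]
By \eqref{eq:mixing} and the Cauchy--Schwarz inequality, both $\sum_jv_jA_j$ and $\sum_jv_jB_j$ have norm at most $\sqrt{2/L}\,|v|$. Finally, let $t>0$ be small. Replace the $A_j$ and $B_j$ by polynomials so close to them that the error $E=\mathrm{Id}-\sum_jA_jB_j$ has norm at most $t^2$, and adjoin the pair $A_0=t\,\mathrm{Id}$, $B_0=E/t$. For sufficiently small $t$ and sufficiently close approximations, all the required bounds hold.
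\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
Say that an operator has finite range if its Haar matrix is supported where $\sigma(I,J)\ge\sigma_0$, for some $\sigma_0>0$. Such operators form an algebra, since $\sigma(I,J)\ge\sigma_0$ and $\sigma(J,J')\ge\sigma_0$ imply $\sigma(I,J')\ge\sigma_0^2/2$. By Lemma~\ref{lem:haar}, its norm closure contains every cancellative Calder\'on--Zygmund operator. We can therefore choose operators $V_j'$ of finite range with $\sum_j\|V_j-V_j'\|^2\le\e^2$. Then $\|\sum_jv_jV_j'\|\le2\e|v|$.

Take $m$ so large that the matrices of all the $V_j'$ are supported where $\sigma\ge\delta^m$. For an $m$-block $\B$, let
\[
 \B^+=\{J:\sigma(I,J)\ge\delta^m\text{ for some }I\in\B\}.
\]
Since $P_\B V_j'=P_\B V_j'P_{\B^+}$, we have
\[
 \Big\|P_\B\sum_jv_jV_jg\Big\|_2\le|v|\Big(2\e\|P_{\B^+}g\|_2+\Big(\sum_j\|P_\B(V_j-V_j')g\|_2^2\Big)^{1/2}\Big).
\]
Thus the first inequality in \eqref{eq:block} holds with
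\[
 W_\B g=\sqrt2\,\Big(2\e P_{\B^+}g,\ \big(P_\B(V_j-V_j')g\big)_j\Big).
\]
The second will follow once we know that the overlap of the sets $\B^+$ is bounded independently of $m$.

Let $J\in\B^+$, where $\B$ is determined by $s$ and $Q$, and take $I\in\B$ with $\sigma(I,J)\ge\delta^m$. Then $|n(I)-n(J)|\le m$, which leaves at most three values of $s$ for a given $J$. Also
\[
 d(y_J,Q)\le d(y_J,y_I)\le\delta^{-m}\ell_I\le\delta^{(s-1)m}.
\]
Since $Q$ has generation $(s-1)m$, the doubling property leaves only boundedly many choices of $Q$.
\end{proof}

\begin{remark}
Testing \eqref{eq:main} on tensor products shows that (H1) is necessary. We do not claim that (H2) is necessary, or that our value of $L$ is optimal.
\end{remark}

\begin{remark}
Suppose that the operators in the families $\T_i$ are real, as they will be in Theorem~\ref{thm:examples}. Then the lower bound in \eqref{eq:main} holds on $L^p(\wX)$ for every $1<p<\infty$. Indeed, $C_T(f,g)=-C_{T^t}(g,f)$, and $T^t=T^*$ lies in the span of the family. So a bound for all the commutators on $L^p$ gives a bound on $L^{p'}$, and hence on $L^2$ by interpolation.
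\end{remark}

\section{Families satisfying the criterion}\label{sec:examples}

The space $X$ has \emph{reverse doubling} if there is $\alpha>0$ such that $V(x,tr)\gtrsim t^\alpha V(x,r)$ for all $x\in X$, $r>0$ and $t\ge1$. Examples include Euclidean spaces with doubling weights, stratified Lie groups, unbounded Ahlfors regular sets, and all unbounded connected spaces of homogeneous type. Every atomless space of homogeneous type of infinite measure acquires this property when it is given the measure distance of~\cite{MS}.

\begin{theorem}\label{thm:examples}
Suppose that $X$ has reverse doubling. There are real cancellative Calder\'on--Zygmund operators $T_0,S_1,S_2$ on $X$ with the following properties.
\begin{enumerate}
\item[(a)] The operator $T_0$ is self-adjoint, and $\{T_0\}$ satisfies {\rm(H1)}.
\item[(b)] Any family containing $S_1,S_2,S_1^*,S_2^*$ satisfies {\rm(H2)} for every $L$.
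\end{enumerate}
Consequently, on any finite product of such spaces, \eqref{eq:main} holds with the family $\{T_0,S_1,S_2,S_1^*,S_2^*\}$ on each factor. On $\R^n$, the operator $T_0$ may be replaced by the Riesz transforms.
\end{theorem}

\begin{proof}
(a) Let $r_n=\tau^n$, where $\tau$ is small. Take a maximal $r_n$-separated set of points $z$, and normalize the functions $(3-d(\cdot,z)/r_n)_+$ to form a partition of unity $(\phi_z)$. Put
\[
 H_n(x,y)=\sum_z\frac{\phi_z(x)\phi_z(y)}{\int\phi_z\,d\mu}.
\]
This kernel is symmetric, has integral one in each variable, and vanishes for $d(x,y)\ge6r_n$. It is $O(1/V(x,r_n))$, and it is Lipschitz at scale $r_n$ with the same normalization. Moreover $H_n(x,y)\gtrsim1/V(x,r_n)$ for $d(x,y)\le r_n$. None of these constants depends on $\tau$. Define
\[
 T_0=\sum_{n\in\Z}(H_{2n}-H_{2n+1}).
\]
The series converges strongly on $L^2$ by the Cotlar--Stein lemma. Reverse doubling gives
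\begin{equation}\label{eq:rd}
 \sum_{n:\,r_n\ge r}\frac1{V(x,r_n)}\lesssim\frac1{V(x,r)},
\end{equation}
so the partial sums have uniform Calder\'on--Zygmund kernel bounds. For $y\in L^2_0$, their values at $y$ have integral zero and uniformly integrable tails. Hence $T_0$ is a self-adjoint cancellative Calder\'on--Zygmund operator.

Let $6r_{2n+1}\le d(x,y)\le r_{2n}$. The kernels finer than $H_{2n}$ vanish at $(x,y)$, and the coarser ones contribute $O(\tau^\alpha/V(x,r_{2n}))$. Thus, if $\tau$ is small, the kernel of $T_0$ satisfies $K_0(x,y)\gtrsim1/V(x,r_{2n})$ in this range.

We finish by the median argument of~\cite{LOR}. By reverse doubling there is $c_1\in(0,1/2)$ such that no annulus $B(x_0,R/2)\setminus B(x_0,c_1R)$ is empty. We may assume that $12\tau\le c_1$. Given $B=B(x_0,r)$, let $R$ be the smallest number $r_{2n}$ with $c_1R\ge4r$. Let $B'$ be a ball of radius $r$ centered in the above annulus. All distances between $B$ and $B'$ lie in $[c_1R/2,R]$, so $K_0\gtrsim1/\mu(B)$ on $B\times B'$.

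Since $T_0$ is real, we may assume that $b$ is real. Let $t$ be a median of $b$ on $B'$, and put $E=B\cap\{b\ge t\}$ and $E'=B'\cap\{b\le t\}$. Then
\[
 \int_B(b-t)_+\,d\mu\lesssim\int_E\int_{E'}K_0(x,y)\big(b(x)-b(y)\big)\,d\mu(y)\,d\mu(x)\lesssim\|[T_0,b]\|\,\mu(B).
\]
The same bound holds for $(b-t)_-$, and (H1) follows.

(b) We use the following result of Auscher and Hyt\"onen~\cite{AH}. For every sufficiently small $\delta_0$ there are nested sets $\mathcal X^n$, which are $\delta_0^n$-separated and $2\delta_0^n$-dense, and a real orthonormal basis of $L^2(X)$ consisting of functions $\psi^n_y$ with $n\in\Z$ and $y\in\mathcal Y^n=\mathcal X^{n+1}\setminus\mathcal X^n$. These functions have integral zero. For some $\eta,\nu,a>0$ and all $x,x'$ with $d(x,x')\le\delta_0^n$,
\[
 |\psi^n_y(x)|+\Big(\frac{\delta_0^n}{d(x,x')}\Big)^\eta|\psi^n_y(x)-\psi^n_y(x')|\lesssim\frac{\exp\big(-\nu(d(x,y)/\delta_0^n)^a\big)}{V(y,\delta_0^n)^{1/2}} .
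\]

For fixed $n$, the balls $B(y,\delta_0^{n+1}/2)$ with $y\in\mathcal Y^n$ are disjoint, and $y$ is the only point of $\mathcal X^{n+1}$ in its ball. By reverse doubling, $B(y,\delta_0^{n+1}/4)$ cannot be covered by two balls of radius $2\delta_0^{n+2}$ if $\delta_0$ is small. So $B(y,\delta_0^{n+1}/2)$ contains at least three points of $\mathcal X^{n+2}$, and hence two distinct points $y_1,y_2\in\mathcal Y^{n+1}$. Define
\[
 S_1\psi^n_y=\psi^{n+1}_{y_1},\qquad S_2\psi^n_y=\psi^{n+1}_{y_2}.
\]
These operators are isometries with orthogonal ranges. The part of either kernel that comes from generation $n$ is bounded by $V(x,\delta_0^n)^{-1}$ times a rapidly decreasing function of $d(x,x')/\delta_0^n$, where $(x,x')$ are its variables. It satisfies the corresponding H\"older estimates, and has integral zero in each variable. Summing over $n$ with the help of \eqref{eq:rd}, we see as in (a) that $S_1$ and $S_2$ are cancellative Calder\'on--Zygmund operators.

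In a finite-dimensional unital representation $\pi$, the isometries $\pi(S_1)$ and $\pi(S_2)$ would be unitary. This contradicts $S_1^*S_2=0$, and (b) follows. Finally, the Riesz transforms are cancellative and skew-adjoint, and they satisfy (H1) by~\cite{CRW}.
\end{proof}

The last argument also applies to the two shifts of the Meyer basis given in the Introduction.

\section{Weak factorization of $H^1$ and a characterization of $\vmo$}\label{sec:appl}

In this section the families $\T_i$ satisfy the hypotheses of Theorem~\ref{thm:main}. For $\mathbf T=(T_1,\dots,T_k)\in\T_1\times\cdots\times\T_k$ and $F,G\in L^2(\wX)$, put
\[
 C_{\mathbf T}(F,G)=\sum_{Z\subset\{1,\dots,k\}}(-1)^{|Z|}\Big(\prod_{i\in Z}T_i\Big)F\cdot\Big(\prod_{i\notin Z}T_i^t\Big)G ,
\]
where $T_i$ acts in the $i$th variable. On elementary tensors this is the tensor product of the maps $C_{T_i}$. Following~\cite{HLW}, the space $\vmo(\wX)$ is the closure in $\bmo(\wX)$ of the span of the tensor products of Auscher--Hyt\"onen wavelets.

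\begin{theorem}\label{thm:wf}
\textup{(Weak factorization)} Each $C_{\mathbf T}$ is bounded from $L^2(\wX)\times L^2(\wX)$ to $H^1(\wX)$. Conversely, every $h\in H^1(\wX)$ can be written as
\[
 h=\sum_{n=1}^\infty C_{\mathbf T_n}(F_n,G_n),\qquad\sum_{n=1}^\infty\|F_n\|_2\|G_n\|_2\lesssim\|h\|_{H^1(\wX)},
\]
where each $\mathbf T_n$ belongs to $\T_1\times\cdots\times\T_k$.
\end{theorem}

\begin{theorem}\label{thm:vmo}
\textup{(Compactness)} A symbol $b$ belongs to $\vmo(\wX)$ if and only if the commutators $[T_1,[T_2,\dots[T_k,b]\dots]]$ are compact on $L^2(\wX)$ for all choices of $T_i\in\T_i$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:wf}]
For $F,G$ in the algebraic tensor product of the spaces $L^\infty_c(X_i)$, the upper bound in Theorem~\ref{thm:main} and duality give $\|C_{\mathbf T}(F,G)\|_{H^1}\lesssim\|F\|_2\|G\|_2$. This extends to all $F,G$ by density.

Let $\mathcal S$ be the closed absolutely convex hull in $H^1(\wX)$ of the functions $C_{\mathbf T}(F,G)$ with $\|F\|_2,\|G\|_2\le1$. For $b\in\bmo(\wX)$, the lower bound in Theorem~\ref{thm:main} gives
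\[
 \sup_{h\in\mathcal S}|\langle b,h\rangle|=\cc(b)\gtrsim\|b\|_{\bmo}.
\]
By the Hahn--Banach theorem, $\mathcal S$ contains a ball about the origin. Hence any $h$ can be approximated to within $\|h\|_{H^1}/2$ by a finite sum of the required form, with $\sum\|F_n\|_2\|G_n\|_2\lesssim\|h\|_{H^1}$. Repeating this for the successive errors gives the series.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vmo}]
Let $\mathbf j(b)$ be the finite tuple of iterated commutators of $b$. By Theorem~\ref{thm:main}, $\mathbf j$ is an isomorphic embedding of $\bmo(\wX)$.

In one parameter, $[T,\phi]$ is compact if $\phi$ is Lipschitz with bounded support. Indeed, its part within distance $r$ of the diagonal has norm $O(r)$, and the rest is a Hilbert--Schmidt operator. A wavelet is a uniform limit of such functions, so its commutator is compact as well. Tensor products of compact operators are compact. Therefore $\mathbf j(b)$ is compact for every $b\in\vmo(\wX)$.

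Conversely, suppose that $\mathbf j(b)$ is compact. Then $b\in\bmo(\wX)$ by Theorem~\ref{thm:main}. The finite partial sums $b_n$ of its wavelet expansion belong to $\vmo(\wX)$. They are bounded in $\bmo(\wX)$ and converge weak$^*$ to $b$. By the first assertion of Theorem~\ref{thm:wf}, $\mathbf j(b_n)\to\mathbf j(b)$ in the weak operator topology. For a bounded sequence of compact operators with a compact limit, this is weak convergence in the Banach space of compact operators. By Mazur's theorem, $\mathbf j(b)$ lies in the norm closure of $\mathbf j(\vmo(\wX))$. That subspace is closed and $\mathbf j$ is injective, so $b\in\vmo(\wX)$.
\end{proof}

\end{document}
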